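\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hn}{\mathbb{H}}
\newcommand{\mc}{\mathcal}
\newcommand{\T}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\SO}{\mathsf{SO}}
\DeclareMathOperator{\Sp}{\mathsf{Sp}}
\DeclareMathOperator{\SU}{\mathsf{SU}}
\DeclareMathOperator{\U}{\mathsf{U}}
\DeclareMathOperator{\Sl}{\mathsf{SL}}
\DeclareMathOperator{\sign}{\mathsf{sign}}
\DeclareMathOperator{\Td}{\mathsf{Td}}
\DeclareMathOperator{\ke}{\mathsf{Ker}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

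\title[A topological obstruction to hypercomplex integrability]{Almost hypercomplex structures and $\SO^*(4)$-structures -- A topological obstruction to integrability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact hypercomplex manifold $M$ of real dimension eight satisfies $\chi(M)\leq 3\sign(M)$, or equivalently $\hat A(M)\geq 0$. Nothing is assumed about the holonomy of the Obata connection or about special metrics. The inequality follows from a vanishing theorem: $M$ carries a topologically trivial holomorphic line bundle without cohomology in odd degrees. The inequality fails for almost hypercomplex manifolds, even for skew-Hermitian ones. For instance, the simply connected manifold $(K3\times K3)\,\#\,576\,(S^3\times S^5)$ has an $\SO^*(4)$-structure but no hypercomplex structure. Such examples exist with every finitely presented fundamental group.
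\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}
This article concerns the global side of the integrability problem for \textsf{almost hypercomplex structures} $H=\{I,J,K\}$ and for $\SO^*(2n)$-structures. The latter were described by Chrysikos, Gregorovi\v{c} and Winther \cite{CGW1} as pairs $(H,\omega)$, where $\omega$ is a non-degenerate $H$-Hermitian 2-form. They are also called \textsf{almost hypercomplex skew-Hermitian structures}.

In \cite{CGW2} the same authors determined the first-order integrability conditions. In particular, $H$ is integrable exactly when the intrinsic torsion of $(H,\omega)$ is of type $\mc{X}_{3457}$. They also gave topological conditions for the existence of such pairs. Later work treats the curvature and the homogeneous examples in the torsion-free case \cite{CCG, CG}. A basic question remains: if a closed manifold carries an almost hypercomplex structure, or even an $\SO^*(2n)$-structure, must it carry an integrable hypercomplex structure?

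For a single complex structure this question is classical. Van de Ven \cite{VdV} answered it negatively in real dimension four, by an inequality between Chern numbers. In higher dimensions it is a well-known problem of Yau \cite{Yau}. Compact hypercomplex 4-manifolds were classified by Boyer \cite{Boyer}, using the theory of complex surfaces. From dimension eight on there are many non-K\"ahler examples \cite{Joyce}. To our knowledge, no closed almost hypercomplex manifold of dimension greater than four has been shown to admit no hypercomplex structure.

Our main result is that every compact hypercomplex 8-manifold, with its complex orientation, satisfies
\[
\chi(M)\leq 3\sign(M)\,,\qquad\text{equivalently}\qquad c_4[M]\leq 3c_2^2[M]\,,
\]
see Theorem \ref{main}. The bound is sharp, and it is a consequence of integrability. Indeed, in Theorem \ref{examples} we construct closed 8-manifolds, with any finitely presented fundamental group, which have $\SO^*(4)$-structures and on which the bound excludes every hypercomplex structure. So the question above has a negative answer in the lowest dimension considered in \cite{CGW2}. We make no claim about higher dimensions, or about quaternionic structures.

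The inequality says that the Todd genus is non-negative. We obtain it by finding a topologically trivial holomorphic line bundle with $H^1=H^3=0$. The closest earlier work is that of Grantcharov, Lejmi and Verbitsky \cite{GLV}. They showed that if the Obata holonomy lies in $\Sl(2,\Hn)$, then $H^1(\mc{O})$ behaves like the first cohomology of a complex surface. In Section \ref{complexes} we use their Hodge--Riemann argument without the holonomy assumption. For this we twist by a square root of the canonical bundle, an idea of Verbitsky \cite{Ver}, and further by arbitrary topologically trivial abelian instantons. This reduces the problem to a family of overdetermined first-order systems.

In Section \ref{vanishing} we show that the generic system of the family has no non-zero solution. The strategy is modelled on the generic vanishing theorem of Green and Lazarsfeld \cite{GL} and on the Castelnuovo--de Franchis lemma. In K\"ahler geometry, the exceptions to such a statement come from fibrations over curves. Here an exception would produce a parallel Riemannian foliation, and we rule this out. The key fact belongs to skew-Hermitian linear algebra: the top power of an $H$-Hermitian 2-form has a fixed sign, so an exact one is degenerate everywhere.

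Section \ref{exsection} contains the examples and Section \ref{open} lists some questions. The elementary topological facts that we need are collected in an appendix.

\section{Twisted complexes on hypercomplex 8-manifolds}\label{complexes}

\subsection{Basics on Hermitian forms}
In Sections \ref{complexes} and \ref{vanishing}, $(M,H)$ is a closed connected hypercomplex manifold of dimension eight. We write $\nabla$ for the \textsf{Obata connection}, the unique torsion-free connection preserving $I,J,K$. Tangent spaces, as well as their quaternionic subspaces and quotients, are oriented by $I$.

By the twistor construction \cite{Sal, PP}, $M$ is a real slice of the complex manifold of twistor lines. Hence it has a real analytic structure in which $H$ and $\nabla$ are analytic. We fix an analytic $H$-Hermitian Riemannian metric, obtained by averaging any analytic metric \cite{Morrey}. We use the following conventions.

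\smallskip
\noindent $\bullet$ \ $\Lambda^p$ is the bundle of $(p,0)$-forms with respect to $I$. We let $J$ act on complex 1-forms by $J\xi=\xi\circ J^{-1}$, and multiplicatively on all forms. Then $j\alpha:=J\bar\alpha$ defines a parallel, antilinear, multiplicative map $j:\Lambda^p\to\Lambda^p$ with $j^2=(-1)^p$.

\noindent $\bullet$ \ A complex 1-form $\xi$ has two components in $\Lambda^1$, namely $\xi':=\xi^{1,0}$ and $\xi'':=J\xi^{0,1}$. If $\xi$ is real, then $\xi''=j\xi'$. This gives the identification $T^*_\C M\cong\Lambda^1\otimes\C^2$ of the $\mathsf{EH}$-formalism, in which $I,J,K$ act on the second factor.

\noindent $\bullet$ \ For $(a,b)\in\C^2\setminus\{0\}$, the map $\xi\mapsto a\xi'+b\xi''$ extends to a parallel surjective algebra homomorphism $\pi_{a,b}:\Lambda^\bullet T^*_\C M\to\Lambda^\bullet$.

\noindent $\bullet$ \ A complex 2-form is \textsf{Hermitian} if it is invariant under $I,J,K$. These forms make up the second summand in
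\[
\Lambda^2T^*_\C M\cong(\Lambda^2\otimes S^2\C^2)\oplus S^2(\Lambda^1)\,.
\]
Thus a 2-form is Hermitian if and only if every $\pi_{a,b}$ annihilates it.

\noindent $\bullet$ \ In a unitary basis $z_1,jz_1,z_2,jz_2$ of $\Lambda^1$, the metric defines
\[
\Omega:=z_1\wedge jz_1+z_2\wedge jz_2\,,\qquad \nu:=\Omega\wedge\Omega\,.
\]
Both forms are fixed by $j$. Inequalities in $\Lambda^4$ refer to the trivialization $\nu$. A form $\gamma\in\Lambda^2$ is \textsf{primitive} if $\Omega\wedge\gamma=0$.

\begin{lem}\label{signs}
Let $\alpha,\beta\in\Lambda^1$ and $\gamma\in\Lambda^2$.\\
\textsf{1)} If $\alpha\neq0$, then $\Omega\wedge\alpha\wedge j\alpha>0$.\\
\textsf{2)} We have $\alpha\wedge j\alpha\wedge\beta\wedge j\beta\geq0$, with equality if and only if $\alpha\wedge j\alpha\wedge\beta=0$.\\
\textsf{3)} If $\gamma$ is primitive and non-zero, then $\gamma\wedge j\gamma<0$.
\end{lem}
\begin{proof}
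We may choose the basis so that $\alpha=c\,z_1$ and $\beta=c_1z_1+c_2jz_1+c_3z_2$. The first two expressions are then $\frac12|c|^2\nu$ and $\frac12|c\,c_3|^2\nu$. The primitive forms have the basis
\[
z_1\wedge jz_1-z_2\wedge jz_2\,,\quad z_1\wedge z_2\,,\quad z_1\wedge jz_2\,,\quad jz_1\wedge z_2\,,\quad jz_1\wedge jz_2\,.
\]
For the sesquilinear form $\gamma_1\wedge j\gamma_2/\nu$, these elements are mutually orthogonal and have negative squares.
\end{proof}

On a quaternionic line, the Hermitian 2-forms are the anti-self-dual ones. So a complex Hermitian 2-form $\varphi$ on a quaternionic line satisfies
\begin{equation}\label{asd}
\varphi\wedge\bar\varphi\leq0\,,\quad\text{with equality only if }\varphi=0\,.
\end{equation}
This has a global consequence.

\begin{lem}\label{exact}
Let $r,r_1$ be exact real Hermitian 2-forms on $M$.\\
\textsf{1)} At each point where $r\neq0$, the kernel of $r$ is a quaternionic line contained in $\ke r_1$. In particular, $r\wedge r\wedge r_1=0$ on $M$.\\
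\textsf{2)} Every complex Hermitian 2-form $\varphi$ satisfies $r\wedge r\wedge\varphi\wedge\bar\varphi\geq0$. Where $r\neq0$, equality holds if and only if $\varphi$ restricts to zero on $\ke r$.
\end{lem}
\begin{proof}
At each point, $r$ is the real part of a quaternionic skew-Hermitian form. Such a form can be diagonalized, so $T_xM$ is the sum of two $r$-orthogonal quaternionic lines. By (\ref{asd}) we get $r^4\geq0$. Since $\int_Mr^4=0$, the form $r$ is degenerate everywhere. Its kernel is a quaternionic subspace, hence a line wherever $r\neq0$.

The same applies to $r_1$ and to $r+r_1$. If $r$ and $r_1$ were non-zero at $x$ with different kernels, then $T_xM=\ke r\oplus\ke r_1$, and $r+r_1$ would be non-degenerate at $x$. This proves the first claim. For the second, apply (\ref{asd}) to $r$ on $T_xM/\ke r$ and to $\varphi$ on $\ke r$.
\end{proof}

\subsection{The role of the Obata connection}
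For a complex 1-form $\tau$, put $\nabla^\tau:=\nabla+\tau$ and $\dd_\tau:=\dd+\tau\wedge$. In a real frame $\{e_i\}$ with dual coframe $\{e^i\}$, define operators $\Gamma(\Lambda^p)\to\Gamma(\Lambda^{p+1})$ by
\[
D'_\tau:=\sum_i(e^i)'\wedge\nabla^\tau_{e_i}\,,\qquad D''_\tau:=\sum_i(e^i)''\wedge\nabla^\tau_{e_i}\,.
\]
For $\tau=0$ these are $\partial$ and, up to sign, the operator $\partial_J$ of \cite{Ver}. Directly from the definition,
\begin{equation}\label{jD}
jD'_\tau=D''_{\bar\tau}j\,,\qquad jD''_\tau=-D'_{\bar\tau}j\,.
\end{equation}
If $D$ stands for $D'$, $D''$ or $\dd$, then
\[
D_{\tau_1+\tau_2}(\alpha\wedge\beta)=D_{\tau_1}\alpha\wedge\beta+(-1)^{\deg\alpha}\alpha\wedge D_{\tau_2}\beta\,,\qquad D_{\tau+\dd f}=e^{-f}D_\tau e^{f}\,.
\]
We refer to the last identity as \textsf{gauge invariance}. Since $\nabla$ is torsion-free and $\pi_{a,b}$ is parallel, we also have
\begin{equation}\label{pid}
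\pi_{a,b}\circ\dd_\tau=(aD'_\tau+bD''_\tau)\circ\pi_{a,b}\,.
\end{equation}

\begin{defi}
A 1-form $\tau$ is an \textsf{instanton form} if $\dd\tau$ is Hermitian. For such $\tau$ we set
\[
W_\tau:=\{\alpha\in\Gamma(\Lambda^1): D'_\tau\alpha=D''_\tau\alpha=0\}\,,\qquad P_\tau f:=\frac{\Omega\wedge D'_\tau D''_\tau f}{\nu}\,.
\]
\end{defi}

Closed forms are instanton forms, and so are the real and imaginary parts of an instanton form. As $\dd_\tau^2=\dd\tau\wedge$, relation (\ref{pid}) shows that an instanton form satisfies
\begin{equation}\label{square}
(D'_\tau)^2=(D''_\tau)^2=D'_\tau D''_\tau+D''_\tau D'_\tau=0\,.
\end{equation}
Together with (\ref{jD}), this gives $jW_\tau=W_{\bar\tau}$ and $\overline{P_\tau f}=P_{\bar\tau}\bar f$.

The complex $(\Gamma(\Lambda^\bullet),D'_\tau)$ is conjugate to the Dolbeault complex of a holomorphic line bundle $L_\tau$ on $(M,I)$. This is the trivial smooth line bundle with the operator $\bar\partial+(\bar\tau)^{0,1}$. We write $h^p(\tau):=\dim H^p(M,L_\tau)$.

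Next we fix the gauge. By Lemma \ref{signs}, $P_0$ is a real elliptic operator without zero-order term. All $P_\tau$ have the same symbol, and their index is zero. By the maximum principle, the kernel of $P_0$ consists of the constants and its image contains no non-zero constant. Hence
\begin{equation}\label{split}
C^\infty(M,\R)=\R\oplus P_0\big(C^\infty(M,\R)\big)\,.
\end{equation}
For a real instanton form $\theta$, (\ref{pid}) gives $D'_0\theta''=-D''_0\theta'$. This form is fixed by $j$, so the function
\[
t(\theta):=\Omega\wedge D'_0\theta''/\nu
\]
is real. Note that $t(\dd f)=P_0f$. We define
\[
\T:=\{\text{real instanton forms }\theta\text{ with }t(\theta)\text{ constant}\}\,,\qquad\T_\C:=\T\oplus i\T\,.
\]
By (\ref{split}), each real instanton form is uniquely the sum of an element of $\T$ and an exact form.

\begin{lem}\label{analytic}
The space $\T$ and the spaces $W_\tau$, $\tau\in\T_\C$, are finite-dimensional and consist of real analytic forms.
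\end{lem}
\begin{proof}
Let $\xi\neq0$ be a real covector. If $\theta$ is real and $\xi\wedge\theta$ is Hermitian, then $\theta\in\R\xi$, since a subspace of codimension two is not quaternionic. If moreover $\Omega\wedge\xi'\wedge\theta''=0$, then $\theta=0$. So the system defining $\T$ has injective symbol, and its right-hand side ranges over a one-dimensional space of constants. The system defining $W_\tau$ has injective symbol, because $\xi'$ and $\xi''$ are linearly independent. We now apply elliptic theory with analytic coefficients \cite{MN}, first to $\T$ and then to $W_\tau$.
\end{proof}

Given a positive volume form $\mathsf{vol}$ and $\gamma\in\Gamma(\Lambda^4)$, we abbreviate $\int\gamma:=\int_M(\gamma/\nu)\,\mathsf{vol}$.

\begin{lem}\label{stokes}
There are a positive volume form and an element $\lambda\in\T$ such that
\[
\int D'_\lambda\beta=\int D''_\lambda\beta=0\,,\qquad\forall\ \beta\in\Gamma(\Lambda^3)\,.
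\]
Moreover, $h^p(\tau)=h^{4-p}(\lambda-\tau)$ for all $\tau\in\T_\C$.
\end{lem}
\begin{proof}
Start with any positive volume form, and let $\lambda$ be the real 1-form with $\nabla(\nu^{-1}\otimes\mathsf{vol})=\lambda\otimes\nu^{-1}\otimes\mathsf{vol}$. Define a complex vector field $Y$ by $\xi(Y)=\xi'\wedge\beta/\nu$. Then $(D'_\lambda\beta/\nu)\,\mathsf{vol}$ is the trace of $\nabla(Y\otimes\mathsf{vol})$. Since $\nabla$ is torsion-free, this trace is $\dd(\iota_Y\mathsf{vol})$, and its integral vanishes. The same argument applies to $D''_\lambda$.

It follows that $aD'_{\lambda-\tau}+bD''_{\lambda-\tau}$ is, up to sign, the transpose of $aD'_\tau+bD''_\tau$ under the wedge pairing. Taking $\tau=0$, we see that $\pi_{a,b}(\dd\lambda)=0$, so $\lambda$ is an instanton form. Replacing $\mathsf{vol}$ by $e^f\mathsf{vol}$ adds $\dd f$ to $\lambda$, so we can arrange $\lambda\in\T$. The last claim is the duality between an elliptic complex and its transpose.
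\end{proof}

We keep this volume form from now on. It is a positive multiple of $\nu\wedge\bar\nu$. Hence $\lambda=0$ implies that a multiple of $\nu$ is parallel, so that the holonomy of $\nabla$ lies in $\Sl(2,\Hn)$.

\subsection{The first cohomology}
The following argument adapts the one given in \cite[Section 6]{GLV} for $\lambda=\tau=0$.

\begin{prop}\label{hodge}
\textsf{1)} Let $\tau\in\frac12\lambda+i\T$. If $P_\tau$ is invertible, then $h^1(\tau)\leq\dim W_\tau$.\\
\textsf{2)} If $\T=0$, then $h^1(0)=0$.
\end{prop}
\begin{proof}
\textsf{1)} Let $D'_\tau\alpha=0$. Adding $D'_\tau f$ to $\alpha$ changes $\Omega\wedge D''_\tau\alpha/\nu$ by $-P_\tau f$. So we may assume that $\gamma:=D''_\tau\alpha$ is primitive. We have $D'_\tau\gamma=0$, $j\gamma=-D'_{\bar\tau}j\alpha$ and $\tau+\bar\tau=\lambda$. Therefore
\[
\int\gamma\wedge j\gamma=-\int D'_\lambda(\gamma\wedge j\alpha)=0\,.
\]
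By Lemma \ref{signs}, $\gamma=0$. Thus every class has a representative in $W_\tau$.

\textsf{2)} Here $\lambda=0$. Let $D'_0\alpha=0$. By (\ref{split}) we may assume that $\Omega\wedge D''_0\alpha/\nu$ is constant. After multiplying $\alpha$ by a non-zero number, this constant is real. Then
\[
\gamma:=D''_0\alpha-jD''_0\alpha=D''_0\alpha+D'_0j\alpha
\]
is primitive and $j\gamma=-\gamma$. Since $D''_0j\alpha=jD'_0\alpha=0$, both $D'_0$ and $D''_0$ annihilate $\gamma$. Lemma \ref{stokes} gives $\int\gamma\wedge\gamma=0$, so $\gamma=0$. For $\theta:=\alpha+\bar\alpha$ we obtain
\[
\pi_{a,b}(\dd\theta)=a^2D'_0\alpha+ab\,\gamma+b^2D''_0j\alpha=0\,.
\]
So $\theta$ is an instanton form. As $\T=0$, we have $\theta=\dd f$, and hence $\alpha=D'_0f$.
\end{proof}

To apply the first part we must move the parameter $\tau$.

\begin{lem}\label{identity}
Let $A_\tau$, $\tau\in\T_\C$, be linear differential operators on $M$ which depend polynomially on $\tau$ and have the same injective principal symbol. If one $A_\tau$ is injective, then for every $c\in\T$ the operator $A_\tau$ is injective for all $\tau$ in an open dense subset of $c+i\T$.
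\end{lem}
\begin{proof}
Let $Z\subset\T_\C$ be the set where $A_\tau$ is not injective. Fix $\tau_0$. As an operator between Sobolev spaces, $A_{\tau_0}$ has a kernel $K_0$ of finite dimension $k$ and a closed range $R_0$. For $\tau$ near $\tau_0$, the block $K_0^\perp\to R_0$ of $A_\tau$ is invertible. So $\ke A_\tau$ is isomorphic to the kernel of the Schur complement $S(\tau):K_0\to R_0^\perp$, which is holomorphic in $\tau$.

Hence $Z$ is closed, and near $\tau_0$ it is the zero set of the holomorphic map $\Lambda^kS(\tau)$. By the identity theorem, the interior of $Z$ is closed. If $Z$ contained a non-empty open part of the maximal totally real subspace $c+i\T$, it would have an interior point. Then $Z=\T_\C$, contrary to the assumption.
\end{proof}

\begin{lem}\label{invertible}
If $\T\neq0$, then $P_\tau$ is invertible for some $\tau\in\T$.
\end{lem}
\begin{proof}
Take $0\neq\theta\in\T$ and put $q:=\Omega\wedge\theta'\wedge\theta''/\nu$. This function is non-negative and not identically zero. We have
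\[
P_{s\theta}f=P_0f+s\big(t(\theta)f+B(\dd f)\big)+s^2qf\,,
\]
where $B$ is linear. By (\ref{split}), zero is an algebraically simple eigenvalue of $P_0$. So for small $s$ the spectrum of $P_{s\theta}$ near zero is a single eigenvalue $\mu(s)=\mu_1s+\mu_2s^2+\cdots$, with an eigenfunction $1+sf_1+s^2f_2+\cdots$, both analytic in $s$ \cite[Chapter VII]{Kato}. We may take them real.

The terms of first order give $P_0f_1=\mu_1-t(\theta)$. The right-hand side is constant, so it vanishes and $f_1$ is constant. The terms of second order now give $P_0f_2=\mu_2-q$. If $\mu_2=0$, the maximum principle would force $f_2$ to be constant and $q$ to vanish. Hence $\mu_2\neq0$, and $\mu(s)\neq0$ for small $s\neq0$.
\end{proof}

\section{Generic vanishing via a parallel foliation}\label{vanishing}

Our goal is to show that some $W_\tau$ is trivial. Until the end of Section \ref{meancurv} we assume the opposite:
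\begin{equation}\label{assume}
W_\tau\neq0\,,\qquad\forall\ \tau\in\T_\C\,.
\end{equation}

\subsection{Reduction to a quaternionic line}
Let $\tau$ be an instanton form and $\beta\in W_\tau$. Since $\pi_{a,b}\beta=a\beta$ and $\pi_{a,b}J\beta=-b\beta$, relation (\ref{pid}) shows that
\begin{equation}\label{herm}
\dd_\tau\beta\ \text{ and }\ \dd_\tau J\beta\ \text{ are Hermitian.}
\end{equation}
These two forms determine the covariant derivative of $\beta$. Indeed, $\nabla$ is torsion-free and preserves types, and $J\beta$ has type $(0,1)$, so
\begin{equation}\label{nabla}
(\nabla^\tau_X\beta)(Y)=(\dd_\tau\beta)(X^{0,1},Y^{1,0})+(\dd_\tau J\beta)(X^{1,0},JY^{1,0})\,.
\end{equation}

By (\ref{assume}) we can fix $0\neq\alpha\in W_0$. Then $j\alpha\in W_0$ as well. By Lemma \ref{analytic}, the open set $U:=\{\alpha\neq0\}$ is dense. On $U$ we define a distribution of quaternionic lines by
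\[
F:=\{X\in TU:\alpha(X)=(j\alpha)(X)=0\}\,.
\]
The $(1,0)$-forms vanishing on $F$ are spanned by $\alpha$ and $j\alpha$. Put $\theta:=\alpha+\bar\alpha$, so that $\theta'=\alpha$ and $\theta''=j\alpha$. By (\ref{herm}) this is an instanton form, and $t(\theta)=0$. Thus $\theta$ is a non-zero element of $\T$. In particular, it is not exact.

\begin{prop}\label{rankone}
For every complex instanton form $\tau$ there is a non-zero $\beta\in W_\tau$ which on $U$ has the form
\begin{equation}\label{beta}
\beta=f_1\alpha+f_2\,j\alpha\,,\qquad \dd_\tau f_1|_F=\dd_\tau f_2|_F=0\,.
\end{equation}
\end{prop}
\begin{proof}
First let $\tau\in\frac12(\lambda-\theta)+i\T$ and $\beta\in W_\tau$. We have $D'_\theta j\alpha=\alpha\wedge j\alpha$ and $D'_{\lambda-\theta}(\beta\wedge j\beta)=0$. Hence
\[
\int\alpha\wedge j\alpha\wedge\beta\wedge j\beta=\int D'_\lambda(j\alpha\wedge\beta\wedge j\beta)=0\,,
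\]
and Lemma \ref{signs} gives $\alpha\wedge j\alpha\wedge\beta=0$. So, by (\ref{assume}), the operator
\[
A_\tau\beta:=(D'_\tau\beta,\ D''_\tau\beta,\ \alpha\wedge j\alpha\wedge\beta)
\]
has a non-trivial kernel for all $\tau\in\frac12(\lambda-\theta)+i\T$. By Lemma \ref{identity} this holds for all $\tau\in\T_\C$. By gauge invariance it holds for all instanton forms.

On $U$, an element of $\ke A_\tau$ can be written as $f_1\alpha+f_2\,j\alpha$. Since $\alpha,j\alpha\in W_0$, its differential equations read
\[
\pi_{a,b}(\dd_\tau f_1)\wedge\alpha+\pi_{a,b}(\dd_\tau f_2)\wedge j\alpha=0\,,\qquad\forall\ (a,b)\,.
\]
Wedging with $j\alpha$ and with $\alpha$, we see that $(\dd_\tau f_k)'$ and $(\dd_\tau f_k)''$ lie in the span of $\alpha$ and $j\alpha$, for $k=1,2$. This means that $\dd_\tau f_k$ vanishes on $F$.
\end{proof}

\subsection{The use of exact Hermitian 2-forms}
So far $F$ is defined only on $U$, and we do not know that it is integrable. Lemma \ref{exact} settles both points.

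\begin{prop}\label{parallel}
The distribution $F$ extends to a parallel quaternionic sub-bundle of $TM$, and $\nabla_X\alpha=0$ for all $X\in F$.
\end{prop}
\begin{proof}
We first show that on $U$
\begin{equation}\label{contract}
\iota_X\dd\alpha=\iota_X\dd J\alpha=0\,,\qquad\forall\ X\in F\,.
\end{equation}
The real and imaginary parts of $\dd\alpha$ and $\dd J\alpha$ are exact real Hermitian forms. If all four vanish identically, there is nothing to prove. Otherwise let $r$ be a non-zero one. By analyticity, $V:=U\cap\{r\neq0\}$ is dense. By Lemma \ref{exact}, on $V$ the quaternionic line $\mc{K}:=\ke r$ lies in the kernel of all four forms. So it suffices to prove that $\mc{K}=F$ on $V$.

Suppose that $\mc{K}_x\neq F_x$ for some $x\in V$. Then $TM=\mc{K}\oplus F$ near $x$. Let $s\in\R$, $\tau=is\theta$ and $\beta\in W_\tau$, and put $\varphi:=\dd_\tau\beta$. Since $\tau+\bar\tau=0$, we have
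\[
\dd(r\wedge r\wedge\beta\wedge\bar\varphi)=r\wedge r\wedge\varphi\wedge\bar\varphi-r\wedge r\wedge\beta\wedge\dd\bar\tau\wedge\bar\beta\,.
\]
The last term vanishes, because $r\wedge r\wedge\dd\theta=0$ by Lemma \ref{exact}. We integrate over $M$ and use (\ref{herm}) and the second part of that lemma. It follows that $\dd_\tau\beta$ restricts to zero on $\mc{K}$. The same computation applies to $J\beta$. By (\ref{nabla}),
\begin{equation}\label{KK}
(\nabla^\tau_X\beta)(Y)=0\,,\qquad\forall\ X,Y\in\mc{K}\,.
\end{equation}
For $s=0$, this holds in particular for $\alpha$ and $j\alpha$.

Now let $s\neq0$ and take $\beta$ as in Proposition \ref{rankone}. Then (\ref{KK}) becomes
\[
(\dd_\tau f_1)(X)\,\alpha(Y)+(\dd_\tau f_2)(X)\,(j\alpha)(Y)=0\,,\qquad\forall\ X,Y\in\mc{K}\,.
\]
Near $x$, the restrictions of $\alpha$ and $j\alpha$ to $\mc{K}$ are linearly independent. So $\dd_\tau f_1$ and $\dd_\tau f_2$ vanish on $\mc{K}$. They also vanish on $F$, hence they are zero near $x$.

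The form $\beta$ is analytic and non-zero, and $\dd_\tau^2f_k=f_k\,\dd\tau$. Thus $\dd\theta=0$ near $x$, and so on all of $M$. On the universal cover write $\theta=\dd u$, with $u$ real. Then
\[
\beta=e^{-isu}(c_1\alpha+c_2\,j\alpha)
\]
for constants $(c_1,c_2)\neq(0,0)$. This holds near a lift of $x$, and hence everywhere by analyticity. Consequently $e^{isu}$ descends to $M$. Since $s\neq0$ was arbitrary, all periods of $\theta$ vanish. But $\theta$ is not exact. This contradiction proves (\ref{contract}).

By (\ref{nabla}) and (\ref{contract}), $(\nabla_X\alpha)(Y)=0$ whenever $X\in F$ or $Y\in F$. Since $\nabla$ commutes with $j$, the span of $\alpha$ and $j\alpha$ is parallel on $U$.

Finally, let $y\in M$ be arbitrary. By analyticity, some iterated derivative $\sigma=\nabla_{X_1}\cdots\nabla_{X_k}\alpha$ is non-zero at $y$. Near $y$, the forms $\sigma$ and $j\sigma$ span a smooth sub-bundle, which agrees on the dense set $U$ with the span of $\alpha$ and $j\alpha$. So $F$ extends smoothly to $M$, and the assertions follow by continuity.
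\end{proof}

As $\nabla$ is torsion-free, $F$ is integrable. Moreover, the connection induced on $TM/F$ coincides along $F$ with the Bott connection. Hence a differential form is \textsf{basic} for the foliation $F$ exactly when it is annihilated by contraction with $F$ and is parallel along $F$. For example, $\alpha$ is basic.

\begin{prop}\label{riem}
The foliation $F$ is Riemannian, that is, $TM/F$ has a metric which is parallel along $F$.
\end{prop}
\begin{proof}
Let $R$ be the curvature of $\nabla$. For $X\in F$, put $C(Y,Z):=R(X,Y)Z$ mod $F$. Since $R(Y,Z)X\in F$, the Bianchi identity shows that $C$ is symmetric. It commutes with $I,J,K$ in the second argument, hence in both. So $C(IY,JZ)$ equals both $IJC(Y,Z)$ and $JIC(Y,Z)$, and $C=0$.

Call a section $S$ of a complexified tensor power of $(TM/F)^*$ \textsf{transverse} if it is parallel along $F$. In that case $\nabla S$ is a section of the next tensor power. For $X\in F$ we have
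\[
\nabla^2_{X,Y}S=\nabla^2_{Y,X}S+R(X,Y)S=0\,,
\]
so $\nabla S$ is transverse too. Thus all $\nabla^k\alpha$ are transverse. By analyticity and compactness, there is an $\ell$ such that $\alpha,\nabla\alpha,\dots,\nabla^\ell\alpha$ have no common zero.

Let $g_0$ be an $H$-Hermitian metric on the quaternionic line bundle $TM/F$. It is unique up to a positive function. With $m:=(\ell+1)!$, set
\[
g_T:=\Big(\sum_{k=0}^{\ell}|\nabla^k\alpha|_{g_0}^{2m/(k+1)}\Big)^{1/m}g_0\,.
\]
This smooth metric does not change when $g_0$ is rescaled. It is therefore determined pointwise by $H$ and the tensors $\nabla^k\alpha$, all of which are parallel along $F$. So $g_T$ is parallel along $F$.
\end{proof}

\subsection{The use of the mean curvature}\label{meancurv}
We need the following known results on an oriented Riemannian foliation of a closed oriented manifold. There is a bundle-like metric whose mean curvature 1-form is basic (Dom\'inguez \cite{Dom}). A basic mean curvature form is closed (Kamber--Tondeur \cite{KT}, see also \cite{AL}). Let $\mathsf{v}$ be the leafwise volume form of such a metric, extended by zero on the normal directions, and let $-\kappa$ be the mean curvature form. Rummler's formula \cite{Rum} gives
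\[
\dd(\eta\wedge\mathsf{v})=(\dd\eta+\kappa\wedge\eta)\wedge\mathsf{v}
\]
for every basic form $\eta$ whose degree is one less than the codimension.

In our case we obtain a closed basic real 1-form $\kappa$ and a 4-form $\mathsf{v}$, positive on $F$, such that
\begin{equation}\label{rummler}
\int_M\dd_\kappa\eta\wedge\mathsf{v}=0\qquad\text{for all basic 3-forms }\eta\,.
\end{equation}
If $\kappa=\dd f$ is exact, then $f$ is basic. In that case we replace $\mathsf{v}$ by $e^{-f}\mathsf{v}$ and $\kappa$ by $0$. So we may assume that $\kappa$ is either zero or not exact.

\begin{lem}\label{bochner}
Let $\tau$ be a closed basic complex 1-form with $\tau+\bar\tau=\kappa$. If $\beta\in W_\tau$ satisfies {\rm(\ref{beta})}, then $\nabla^\tau\beta=0$.
\end{lem}
\begin{proof}
Since $\tau|_F=0$, the functions $f_1,f_2$ are constant along $F$. Hence $\beta$ and $J\beta$ are basic on $U$, and by continuity on $M$. So $\varphi:=\dd_\tau\beta$ is basic. By (\ref{herm}), it is a Hermitian form on the quaternionic line bundle $TM/F$. As $\tau$ is closed, $\dd_{\bar\tau}\bar\varphi=0$, and therefore
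\[
\dd_\kappa(\beta\wedge\bar\varphi)=\varphi\wedge\bar\varphi\,.
\]
Now (\ref{rummler}) and (\ref{asd}) give $\varphi=0$. In the same way $\dd_\tau J\beta=0$, and we conclude by (\ref{nabla}).
\end{proof}

\begin{prop}\label{generic}
Assumption {\rm(\ref{assume})} is false. That is, $W_\tau=0$ for some $\tau\in\T_\C$.
\end{prop}
\begin{proof}
Assume (\ref{assume}). We claim that there is a closed basic real 1-form $\vartheta$ which is not exact. If $\kappa\neq0$, take $\vartheta=\kappa$. If $\kappa=0$, then Lemma \ref{bochner} with $\tau=0$ shows that $\alpha$ is parallel, and we take $\vartheta=\theta$.

Choose a loop $c$ with $\int_c\vartheta\neq0$, and put $\tau_s:=\frac12\kappa+is\vartheta$ for $s\in\R$. By Proposition \ref{rankone} and Lemma \ref{bochner}, for each $s$ there is a non-zero $\beta_s\in\Gamma(\Lambda^1)$ with $\nabla\beta_s=-\tau_s\otimes\beta_s$. Such a form has no zeros. Its value at the base point is an eigenvector of the parallel transport of $\nabla$ around $c$, with eigenvalue $\exp\int_c\tau_s$. These numbers fill a circle as $s$ varies, whereas an endomorphism of $\C^4$ has at most four eigenvalues.
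\end{proof}

\subsection{The vanishing theorem and the inequality}
We can now combine the two halves of the argument.

\begin{theorem}\label{vanishthm}
Let $(M,\{I,J,K\})$ be a closed connected hypercomplex manifold of real dimension eight. Then $(M,I)$ carries a topologically trivial holomorphic line bundle $L$ with
\[
H^1(M,L)=H^3(M,L)=0\,.
\]
If $b_1(M)>0$, or if the holonomy of the Obata connection is not contained in $\Sl(2,\Hn)$, then $L$ can be chosen with $H^p(M,L)=0$ for all $p\neq2$.
\end{theorem}
\begin{proof}
Suppose that $\T=0$. Then $\lambda=0$, so $h^3(0)=h^1(0)=0$ by Lemma \ref{stokes} and Proposition \ref{hodge}. We take $L=\mc{O}$. In this case $b_1(M)=0$ and the holonomy lies in $\Sl(2,\Hn)$.

Suppose that $\T\neq0$. We apply Lemma \ref{identity} to the families $P_\tau$ and $(D'_\tau,D''_\tau)$, using Lemma \ref{invertible} and Proposition \ref{generic}. This yields $\tau\in\frac12\lambda+i\T$ such that $P_\tau$ is invertible and $W_\tau=0$. The conjugate $\bar\tau=\lambda-\tau$ has the same two properties. By Proposition \ref{hodge}, $h^1(\tau)=h^1(\bar\tau)=0$. By (\ref{square}), $D'_\tau f=0$ implies $P_\tau f=0$, so also $h^0(\tau)=h^0(\bar\tau)=0$. Duality gives $h^3(\tau)=h^4(\tau)=0$, and we take $L=L_\tau$.
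\end{proof}

\begin{theorem}\label{main}
Every closed hypercomplex manifold $M$ of real dimension eight, with its complex orientation, satisfies $\hat A(M)\geq0$. Equivalently,
\[
\chi(M)\leq3\sign(M)\,,\qquad\text{or}\qquad c_4[M]\leq3c_2^2[M]\,.
\]
\end{theorem}
\begin{proof}
We may assume that $M$ is connected. Let $L$ be as in Theorem \ref{vanishthm}. Since $L$ is topologically trivial, the Riemann--Roch theorem for compact complex manifolds gives
\[
\Td(M,I)=\dim H^0(M,L)+\dim H^2(M,L)+\dim H^4(M,L)\geq0\,.
\]
By Lemma \ref{numbers}, this is equivalent to each of the stated inequalities.
\end{proof}

\section{Non-integrability via examples}\label{exsection}
We first compare the inequality with known hypercomplex manifolds.

\begin{example}
Equality holds for the torus $T^8$, for the Hopf manifolds $S^1\times S^7$, and for the group $\SU(3)$ with the structures of \cite{Joyce}. So Theorem \ref{main} is sharp, also among simply connected manifolds. The inequality is strict for $X:=K3\times K3$, where
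\[
\chi(X)=576\,,\qquad\sign(X)=256\,,\qquad\hat A(X)=4\,.
\]
\end{example}

\begin{example}\label{K3}
The manifold $X$ has an $\SO^*(4)$-structure which induces its complex orientation. Indeed, the $K3$ lattice contains a class of square $-24$. Let $\mc{L}$ be a smooth complex line bundle with this first Chern class. Over a closed oriented connected 4-manifold, $\SU(2)$-bundles are classified by $c_2$. So the tangent bundle of $K3$ is isomorphic to $\mc{L}\oplus\mc{L}^{-1}$, and its structure group reduces from $\Sp(1)$ to $\U(1)=\SO^*(2)$. The claim follows from $\SO^*(2)\times\SO^*(2)\subset\SO^*(4)$.
\end{example}

Connected sums allow us to transfer this structure to a manifold on which it induces the opposite orientation.

\begin{theorem}\label{examples}
For every finitely presented group $\Gamma$ there are infinitely many homotopy types of closed 8-manifolds with fundamental group $\Gamma$ which admit an $\SO^*(4)$-structure, and hence an almost hypercomplex structure, but admit no hypercomplex structure. A simply connected example is
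\[
(K3\times K3)\,\#\,576\,(S^3\times S^5)\,.
\]
\end{theorem}
\begin{proof}
Embed a finite 2-complex with fundamental group $\Gamma$ in $\R^9$, and let $N$ be the boundary of a smooth regular neighbourhood. Then $N$ is a closed stably parallelizable 8-manifold, $\pi_1(N)=\Gamma$, and $\chi(N)$ is even. For $k\geq1$ such that $m:=575k+\chi(N)/2$ is non-negative, put
\[
M:=kX\,\#\,N\,\#\,m(S^3\times S^5)\,.
\]
The example in the statement is the case $N=S^8$, $k=1$. We have $\pi_1(M)=\Gamma$ and, for the connected sum orientation,
\[
\chi(M)=576k+\chi(N)-2(k+m)=-576k\,,\quad\sign(M)=256k\,,\quad\hat A(M)=4k\,.
\]
In particular, different values of $k$ give different homotopy types.

Collapse $M$ onto the wedge of its summands. On the wedge consider the rank 8 bundle which is $TX$ on each copy of $X$ and is trivial on the other summands. Let $\mc{V}$ be its pullback to $M$. By Example \ref{K3}, $\mc{V}$ has structure group $\SO^*(4)$, and its Euler number is $576k$. Since $N$ and $S^3\times S^5$ are stably parallelizable, $\mc{V}$ is stably isomorphic to $TM$.

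Let $\mc{V}^-$ be $\mc{V}$ with the opposite orientation. It is also stably isomorphic to $TM$ as an oriented bundle, because we can reflect a trivial summand. Its Euler number is $-576k=\chi(M)$. Lemma \ref{bundles} gives $TM\cong\mc{V}^-$. Hence $M$ admits an $\SO^*(4)$-structure.

Now consider any almost hypercomplex structure on $M$. Suppose that it induces $\varepsilon=\pm1$ times the connected sum orientation. By Lemma \ref{numbers},
\[
48\cdot4k\varepsilon=3\cdot256k\varepsilon+576k\,,
\]
so $\varepsilon=-1$. For its complex orientation we thus have $\hat A(M)=-4k<0$. By Theorem \ref{main}, the structure is not integrable.
\end{proof}

In the terminology of \cite[Section 1.4]{CGW2}, this has the following meaning.

\begin{corol}
\textsf{1)} On the manifolds of Theorem \ref{examples}, every $\SO^*(4)$-structure has a non-zero intrinsic torsion component in $\mc{X}_1\oplus\mc{X}_2\oplus\mc{X}_6$.\\
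\textsf{2)} If a closed 8-manifold with $b_2(M)=0$ has an $\SO^*(4)$-structure of type $\mc{X}_{3457}$, then $\chi(M)\geq0$.
\end{corol}
\begin{proof}
These three components form the intrinsic torsion of the underlying almost hypercomplex structure \cite{CGW2}. This gives the first claim.

For the second, reduce the structure group to the maximal compact subgroup $\U(2)$. Then $(TM,I)\cong\mc{W}\oplus\overline{\mc{W}}$ for a complex bundle $\mc{W}$ of rank two. Rationally $c_1(\mc{W})=0$, so $c_2(M)=2c_2(\mc{W})$ and $c_4(M)=c_2(\mc{W})^2$. Therefore $3c_2^2[M]-c_4[M]=11\chi(M)$, and Theorem \ref{main} applies.
\end{proof}

\section{Remaining questions}\label{open}
The results above suggest the following problems, which we have not solved.
\begin{itemize}
\item[${\sf I)}$] Does $\chi\leq3\sign$ hold for all compact quaternionic 8-manifolds? Equality holds for the three Wolf spaces of this dimension. Our proof moves the twisting form along $\lambda$, and this freedom is not available for a general quaternionic structure.
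\item[${\sf II)}$] Is there an obstruction to integrability in dimension $4n\geq12$? Proposition \ref{hodge} uses that $\Lambda^4$ is the top degree, and for $n\geq3$ further odd degrees would have to be controlled.
\item[${\sf III)}$] Can a closed 8-manifold with an $\SO^*(4)$-structure of type $\mc{X}_{1567}$, that is with $\dd\omega=0$, have negative $\hat A$-genus?
\item[${\sf IV)}$] Can a compact hypercomplex 8-manifold with $\T\neq0$ have positive $\hat A$-genus?
\end{itemize}

\appendix
\section{Topology of almost hypercomplex 8-manifolds}
We record two standard facts used above.

\begin{lem}\label{numbers}
A closed almost hypercomplex 8-manifold, with its complex orientation, satisfies
\[
\Td(M,I)=\hat A(M)=\frac{3c_2^2[M]-c_4[M]}{720}=\frac{3\sign(M)-\chi(M)}{48}\,.
\]
\end{lem}
\begin{proof}
The form $\nu$ trivializes $\Lambda^4$, so $c_1=0$. Hence the Todd and $\hat A$-genera agree, and they equal $(3c_2^2-c_4)[M]/720$. Rationally $p_1=-2c_2$ and $p_2=2c_4+c_2^2$. The signature theorem gives
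\[
45\sign(M)=(7p_2-p_1^2)[M]=(14c_4+3c_2^2)[M]\,.
\]
Together with $\chi(M)=c_4[M]$, this yields the last equality.
\end{proof}

\begin{lem}\label{bundles}
Two oriented vector bundles of rank $8$ over a closed connected oriented 8-manifold are isomorphic if they are stably isomorphic as oriented bundles and have the same Euler number.
\end{lem}
\begin{proof}
The bundles define two lifts of one map $M\to B\SO$ to $B\SO(8)$. The fibre $\SO/\SO(8)$ is 7-connected with $\pi_8\cong\Z$, so the lifts differ by a single class in $H^8(M;\Z)\cong\Z$. The generator of $\pi_8(\SO/\SO(8))$ corresponds to $TS^8$, whose Euler number is $2$. So the Euler numbers differ by twice the difference class, and this class vanishes.
\end{proof}

\end{document}
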